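\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rE}{\mathord{\text{\rm E}}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\Ball}{\mathord{\text{\rm Ball}}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Prime states on type III factors]{Prime states on type III factors and \\ minimal self-joinings of the modular flow}
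\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every McDuff factor of type ${\rm III_1}$ with separable predual that has an extremal almost periodic state, we construct a state whose modular flow has minimal self-joinings. The factor is then generated by the modular orbit of any nonscalar element, and the only automorphisms preserving the state are the modular ones. This applies to $Q \ovt R_\infty$ for every factor $Q$ that is not of type ${\rm III_1}$, amenable or not. We also prove that on any nonamenable type ${\rm III_1}$ factor, the modular flow of a generic state leaves no nontrivial amenable subalgebra invariant.
\end{abstract}

\subjclass[2010]{46L10, 46L36, 46L55}
\keywords{Type ${\rm III}$ factors; Modular flow; Minimal self-joinings; Prime states}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra with a normal faithful state $\varphi$. A {\em subsystem} of $(M,\varphi)$ is a von Neumann subalgebra that is globally invariant under the modular flow $\sigma^\varphi$. We call $\varphi$ {\em prime} if $\C1$ and $M$ are its only subsystems. A {\em Markov map} of $(M,\varphi)$ is a unital completely positive map $\Phi : M \to M$ that preserves $\varphi$ and commutes with $\sigma^\varphi$. Markov maps are the self-joinings of the modular flow (see \cite{Du08, BCM18}). They include the expectations onto subsystems and the automorphisms preserving $\varphi$. Every positive measure $\rho$ on $\R$ of mass at most $1$ gives a Markov map
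\begin{equation}\label{eq-MSJ}
\Phi(x) = \int_\R \sigma_t^\varphi(x) \rd\rho(t) + (1 - \rho(\R))\, \varphi(x) 1 .
\end{equation}
We say that $\varphi$ has {\em minimal self-joinings} (abbreviated MSJ) if there are no others.

Work on type ${\rm III_1}$ factors has mostly looked for states with large subsystems. Haagerup \cite{Ha85} showed that Connes' bicentralizer problem amounts to finding a state with irreducible centralizer. Houdayer and Popa \cite{HP17} constructed a singular maximal abelian subalgebra inside any such centralizer. Since the solution of the bicentralizer problem by Houdayer and Marrakchi \cite{HM26}, both results hold for all type ${\rm III_1}$ factors with separable predual. In the opposite direction, Marrakchi and Vaes \cite{MV23} proved that a generic state on such a factor is {\em ergodic}, that is, has trivial centralizer. An ergodic state may still have many subsystems and symmetries: for a quasi-free or free quasi-free state, every invariant subspace of the one-particle space gives one of each. So one can ask of a state what singularity asks of an abelian subalgebra, namely that it have only the obvious symmetries, and moreover no subsystems.

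For measure preserving transformations, such examples go back to Ornstein \cite{Or72} and Rudolph \cite{Ru79}. They rest on approximating the whole system by finite towers, which is not possible in a nonamenable factor.

We prove here that amenability is not needed. Every McDuff factor of type ${\rm III_1}$ with an extremal almost periodic state has a state with MSJ (see Theorem \ref{thm-MSJ}). Examples are $Q \ovt R_\infty$, where $R_\infty$ is the injective type ${\rm III_1}$ factor and $Q$ is any factor of type ${\rm II}$ or ${\rm III}_\lambda$, $0 \leq \lambda < 1$. Thus $Q$ may be a free group factor or have property (T), and yet the modular orbit of any nonscalar element generates $Q \ovt R_\infty$. It follows that every factor embeds with expectation into one that has a prime state (see Corollaries \ref{cor-prime} and \ref{cor-examples}). We do not obtain prime states on all type ${\rm III_1}$ factors. What we prove in that generality is weaker: there is always a state with no amenable subsystem other than $\C1$ and possibly $M$, and such states are generic if $M$ is nonamenable (see Theorem \ref{thm-generic} and Corollary \ref{cor-all}).

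The main step is Lemma \ref{lem-key}. It gives one finite partition of unity such that, in every bimodule, the vectors commuting with the partition behave like almost central vectors. Its proof combines Popa's local quantization with a twist of a commuting matrix algebra by a diagonal unitary, a device familiar from the decomposition results of Ge and Popa \cite{GP96}. The outline of the rest comes from ergodic theory. Randomly chosen eigenvalues replace the random spacers of \cite{Or72}, and we deduce MSJ from an approximation of joinings by averages of the flow, as is done for mixing rank one maps (see \cite{Ki88}). Separating frequencies by perturbing a state along a partition already appears in \cite{MV23}.

\section*{Notation}

All von Neumann algebras have separable predual, and states are normal and faithful unless we say otherwise. We denote by $\xi_\varphi \in \rL^2(M)_+$ the vector of a state $\varphi$, by $\Delta_\varphi$ its modular operator and by $M_\varphi$ its centralizer. We write $\|x\|_\varphi = \|x\xi_\varphi\|$ and
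$$(x \mid y)_\varphi = \langle x \xi_\varphi y^*, \xi_\varphi\rangle = \langle \Delta_\varphi^{1/4} x\xi_\varphi, \Delta_\varphi^{1/4} y\xi_\varphi \rangle, \qquad |x|_\varphi = (x \mid x)_\varphi^{1/2}.$$
Then $|x|_\varphi^2 \leq \|x\|_\varphi \|x\|_\infty$. The $\varphi$-preserving expectation $\rE_Q$ onto a subsystem $Q$ is an orthogonal projection for $(\,\cdot \mid \cdot\,)_\varphi$. If $\varphi_n \to \varphi$ in norm, then $\xi_{\varphi_n} \to \xi_\varphi$ and $\sigma_t^{\varphi_n}(x) \to \sigma_t^\varphi(x)$ strongly (see \cite[Chapter IX]{Ta03}).

Bimodules are Hilbert spaces with commuting normal left and right actions. We call a vector $\zeta$ in an $M$-bimodule {\em subordinate} to $\varphi$ if $\|a\zeta\| \leq \|a\xi_\varphi\|$ and $\|\zeta a\| \leq \|\xi_\varphi a\|$ for all $a \in M$. These vectors form a convex set that is stable under conjugation by $\mathcal U(M_\varphi)$.

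Put $M(\varphi,\lambda) = \{x \in M : \sigma_t^\varphi(x) = e^{\ri t\lambda}x, \forall t \in \R\}$. An element has {\em finite spectrum} if it is a finite sum of such eigenoperators, and $\varphi$ is {\em almost periodic} if these elements are $\sigma$-weakly dense. We call $\varphi$ {\em extremal} if it is almost periodic and $(M_\varphi)' \cap M = \C1$.

Let $\varphi$ be an extremal state on a type ${\rm III_1}$ factor and let $\Lambda = \{\lambda : M(\varphi,\lambda) \neq 0\}$ be its point spectrum. Then $M_\varphi$ is a type ${\rm II_1}$ factor. So, by polar decomposition, $p M(\varphi,\lambda) q$ contains a nonzero partial isometry for all $\lambda \in \Lambda$ and all nonzero projections $p, q \in M_\varphi$. Hence $\Lambda$ is a countable subgroup of $\R$, and it is dense because $\log \Delta_\varphi$ has spectrum $\R$. We regard $\R$ as a subgroup of the compact metrizable group $G = \widehat\Lambda$. The modular flow extends to a $\varphi$-preserving action $(\sigma_g^\varphi)_{g \in G}$.

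\section{Minimal self-joinings on McDuff factors of type ${\rm III_1}$}\label{section:MSJ}

The first lemma is a form of Popa's local quantization.

\begin{lem}[{\cite{Po81, Po92}}]\label{lem-paving}
Let $\varphi$ be a state on $M$ such that $N = M_\varphi$ is a type ${\rm II_1}$ factor with $N' \cap M = \C1$. Let $F \subset \ker \varphi$ be finite and $\delta > 0$.

There are arbitrarily large $m$ and partitions of unity $f_1, \dots, f_m \in N$ with $\varphi(f_k) = 1/m$ such that $\|\sum_k f_k x f_k\|_\varphi < \delta$ for all $x \in F$.
\end{lem}

\begin{proof}
By \cite[Theorem A.1.2]{Po92}, there is a finite dimensional abelian $D \subset N$ with $\|\rE_{D' \cap N}(\rE_N(x))\|_\varphi < \delta/2$ for $x \in F$. By \cite[Theorem 2.5]{Po81}, in the form \cite[Lemma 1]{HP17}, there is a finite dimensional abelian $A$ with $D \subset A \subset N$ and $\|\rE_{A' \cap M}(x) - \rE_A(x)\|_\varphi < \delta/2$. Since $A \subset D' \cap N$, we get $\|\rE_{A' \cap M}(x)\|_\varphi < \delta$. Perturb the minimal projections of $A$ so that their traces are rational, then subdivide them.
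\end{proof}

\begin{lem}\label{lem-extremal}
Let $\varphi$ be an extremal state on a type ${\rm III_1}$ factor $M$, with point spectrum $\Lambda$.
\begin{enumerate}
\item Let $h = \sum_i \lambda_i p_i$, where $(p_i)$ is a finite partition of unity in $M_\varphi$ and $\lambda_i \in \Lambda$. Then $\psi = \varphi(e^h \,\cdot\,)/\varphi(e^h)$ is extremal, with the same point spectrum and the same elements of finite spectrum as $\varphi$.
\item Let $F \subset M$ be a finite set of elements of finite spectrum and $\delta > 0$. There are a finite set $U \subset \mathcal U(M_\varphi)$ and $\delta' > 0$ with the following property. For any vector $Z$ subordinate to $\varphi$, in any $M$-bimodule, such that $\max_{u \in U} \|uZ - Zu\| \leq \delta'$, there is a positive measure $\nu$ on $G$ of mass at most $1$ with
$$\forall x, y \in F, \quad \Big| \langle xZy^*, Z\rangle - \int_G (\sigma_g^\varphi(x) \mid y)_\varphi \rd\nu(g) \Big| \leq \delta.$$
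\end{enumerate}
\end{lem}

\begin{proof}
Put $N = M_\varphi$.

(1) We have $\sigma_t^\psi = \Ad(e^{\ri th}) \circ \sigma_t^\varphi$, so $p_i M(\varphi,\lambda) p_j = p_i M(\psi, \lambda + \lambda_i - \lambda_j) p_j$. This gives everything except irreducibility. An element of $(M_\psi)' \cap M$ commutes with each $p_i N p_i$, so it has the form $\sum_i c_i p_i$ with $c_i \in \C$. It also commutes with $p_i M(\varphi, \lambda_j - \lambda_i) p_j \neq 0$, so $c_i = c_j$.

(2) Let $L_Z$ be the contraction $\xi_\varphi a \mapsto Za$. Then $\Theta_Z(x) = L_Z^* x L_Z$ is a completely positive contraction of $M$ with $(\Theta_Z(x) \mid y)_\varphi = \langle xZy^*, Z\rangle$. For $u \in \mathcal U(N)$ and $x, y \in \Ball(M)$, we have
$$|(\Theta_Z(ux) - u\Theta_Z(x) \mid y)_\varphi| = |\langle xZy^*, u^*Z - Zu^*\rangle| \leq \|uZ - Zu\|.$$
So, as $U$ increases and $\delta' \to 0$, every pointwise $\sigma$-weak limit $\Theta$ of such maps is $N$-bimodular. By compactness, it suffices to show that an $N$-bimodular completely positive contraction $\Theta$ agrees with some $\int_G \sigma_g^\varphi \rd\nu(g)$ on eigenoperators.

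Take a nonzero partial isometry $v \in M(\varphi,\lambda)$ and put $e = v^*v$. Then $v^*\Theta(v) \in (eNe)' \cap eMe = \C e$, so $\Theta(v) = f(\lambda) v$ for some scalar $f(\lambda)$. Since $NeN$ spans $N$, the set $NvN$ spans $M(\varphi,\lambda)$. Hence $\Theta$ is multiplication by $f(\lambda)$ on that space. Given $\lambda_1, \dots, \lambda_k \in \Lambda$, choose partial isometries $v_i \in M(\varphi,\lambda_i)$ with a common range projection $q \neq 0$. Then $[f(\lambda_j - \lambda_i) q]_{i,j} = [v_i \Theta(v_i^* v_j) v_j^*]_{i,j} \geq 0$. Thus $f$ is positive definite with $f(0) \leq 1$, and Bochner's theorem gives $\nu$.
\end{proof}

In the next lemma it is essential that the partition does not depend on the bimodule.

\begin{lem}\label{lem-key}
Let $\varphi$ be an extremal state on a type ${\rm III_1}$ factor $M$. Let $F \subset \Ball(M)$ be a finite set of elements of finite spectrum, put $F_0 = F \cap \ker\varphi$, and let $\varepsilon > 0$.

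For every large enough $K$, writing $\widetilde\varphi = \varphi \otimes \tr$ on $M \otimes \bM_K$, there is a partition of unity $p_1, \dots, p_K \in M_\varphi \otimes \bM_K$ with $\widetilde\varphi(p_i) = 1/K$ and the following properties.
\begin{itemize}
\item[(a)] $\|\sum_i p_i x p_i\|_{\widetilde\varphi} \leq \varepsilon$ for all $x \in F_0$.
\item[(b)] For every unitary $a \in \sum_i \C p_i$, all $x \in F_0$ and all $y \in \Ball(M)$,
$$\big| (axa^* \mid y)_{\widetilde\varphi} - |\widetilde\varphi(a)|^2 (x \mid y)_\varphi \big| \leq \varepsilon.$$
\item[(c)] For any vector $\zeta$ subordinate to $\widetilde\varphi$, in any $M \otimes \bM_K$-bimodule, that commutes with all the $p_i$, there is a positive measure $\nu$ on $G$ of mass at most $1$ with
$$\forall x \in F_0,\ y \in F, \quad \Big| \langle x\zeta y^*, \zeta\rangle - \int_G (\sigma_g^\varphi(x) \mid y)_\varphi \rd\nu(g) \Big| \leq \varepsilon.$$
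\end{itemize}
\end{lem}

\begin{proof}
Put $N = M_\varphi$ and $\delta = \varepsilon/6$, and take $U, \delta'$ as in Lemma \ref{lem-extremal}(2). Throughout, $x \in F_0$ and $y \in \Ball(M)$. Take $f_1, \dots, f_m$ as in Lemma \ref{lem-paving} for $F_0$ and $\delta$, with $4/(m-1) \leq \delta$. Write $a_d = \sum_k f_k a f_k$ for $a \in M$, so that $\|x_d\|_\varphi \leq \delta$. Choose matrix units $e_{kl} \in N$ with $e_{kk} = f_k$, and let $N_1$ be their relative commutant in $N$.

{\bf A random unitary.} Choose a finitely supported symmetric probability measure $\mu$ on $\mathcal U(N_1)$ such that $\mu(1) \geq 1/2$ and $U$ lies in the span of the $e_{kl}w$ with $\mu(w) > 0$. On any bimodule, the operator $T\eta = \sum_w \mu(w) w\eta w^*$ satisfies $0 \leq T \leq 1$, and
$$\mu(w) \|w (T^r\eta) - (T^r\eta) w\|^2 \leq 2 \langle (1-T)T^{2r}\eta, \eta\rangle \leq \|\eta\|^2/r.$$
So we can fix $r$, independently of the bimodule, such that
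\begin{equation}\label{eq-central}
\max_{u \in U}\|u(T^r\eta) - (T^r\eta)u\| \leq \delta'
\end{equation}
whenever $\|\eta\| \leq 1$ and $\eta$ commutes with all the $e_{kl}$.

Let $\theta_1, \dots, \theta_m$ be uniform in $\{\pm1, \pm\ri\}$, let $w_1, \dots, w_m$ have law $\mu^{*r}$, and let $\pi$ be a uniform permutation of $\{1, \dots, m\}$, all independent. The random unitary
$$u = \sum_k \theta_k\, w_k\, e_{k\pi(k)} \in N$$
has a finitely supported law, which we denote by $\mathbf m$. Put $\overline a = \bE(u^*au)$ for $a \in M$. Averaging over the phases gives $\overline x = \bE(u^*x_d u)$, so $\|\overline x\|_\varphi \leq \delta$.

{\bf Decorrelation.} Let $z$ be any vector subordinate to $\varphi$. Put $z^u = uzu^*$ and $Z = \bE(z^u)$; both are subordinate to $\varphi$. We claim that
\begin{equation}\label{eq-decorrelation}
\max_{v \in U}\|vZ - Zv\| \leq \delta' \quad \text{and} \quad \big| \bE\langle xz^uy^*, z^u\rangle - \langle xZy^*, Z\rangle \big| \leq 3\delta.
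\end{equation}
The vectors $z_i = \sum_k e_{ki} z e_{ik}$ and $Z_i = T^r z_i$ commute with the $e_{kl}$, and $\sum_i \|Z_i\|^2 \leq \sum_i \|z_i\|^2 \leq m$. The block $f_k z^u f_l$ depends on the phases only through the factor $\theta_k\overline{\theta_l}$, and
$$f_k z^u f_k = f_k\, w_k z_{\pi(k)} w_k^*.$$
Hence $Z = \frac1m \sum_i Z_i = T^r(\frac1m\sum_i z_i)$, and \eqref{eq-central} gives the first half of the claim.

Now expand both copies of $z^u$ into blocks. After averaging over the phases, the only terms left pair a block with itself, or pair two distinct diagonal blocks. The terms of the first kind add up to $\bE\langle x_d z^u y_d^*, z^u\rangle$, which has modulus at most $\delta$. In the terms of the second kind, $w_k$ and $w_l$ are independent. Writing $x' = x - x_d$, these terms therefore add up to
\begin{align*}
\sum_{k \neq l} \bE\langle x f_l Z_{\pi(l)} y^*, f_k Z_{\pi(k)}\rangle
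&= \frac{1}{m(m-1)} \sum_{i \neq j} \langle x' Z_j y^*, Z_i\rangle \\
&= \frac{m}{m-1}\langle x'Zy^*, Z\rangle - \frac{1}{m(m-1)}\sum_i \langle x' Z_i y^*, Z_i\rangle.
\end{align*}
Since $\|x'\|_\infty \leq 2$, this is within $4/(m-1) \leq \delta$ of $\langle x'Zy^*, Z\rangle$, hence within $2\delta$ of $\langle xZy^*, Z\rangle$. This proves \eqref{eq-decorrelation}.

{\bf The partition.} For every large enough $K$, there is a family $(u_\alpha)_{\alpha \in \Z/K\Z}$ in the support of $\mathbf m$ such that, for each $\gamma \neq 0$, the empirical law of the pairs $(u_\alpha, u_{\alpha-\gamma})$ is within $\delta$ of $\mathbf m \otimes \mathbf m$ in $\ell^1$-norm. Indeed, sample the $u_\alpha$ independently. Changing one of them changes at most two pairs, so by the bounded differences inequality each $\gamma$ fails with probability exponentially small in $K$. Taking marginals, the empirical law of the $u_\alpha$ is within $\delta$ of $\mathbf m$.

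Let $E_{\alpha\beta}$ be the matrix units of $\bM_K$. Put $W = \sum_\alpha u_\alpha E_{\alpha\alpha}$ and $S = \sum_\alpha E_{\alpha+1,\alpha}$, and let $p_1, \dots, p_K$ be the minimal spectral projections of $WSW^*$. Then
$$\sum_i p_i x p_i = W \Big(\frac1K \sum_\alpha u_\alpha^* x u_\alpha\Big) W^*,$$
which has $\|\cdot\|_{\widetilde\varphi}$-norm at most $\|\overline x\|_\varphi + \delta \leq 2\delta$. This gives (a).

Let $\zeta$ be as in (c). The vector $W^*\zeta W$ commutes with $S$, so it has the form $\sum_{\alpha,\gamma} E_{\alpha,\alpha-\gamma}\, z_\gamma$ with each $z_\gamma$ central for $\bM_K$. For $a \in M$, we have $\sum_\gamma \|az_\gamma\|^2 = \|aW^*\zeta W\|^2 \leq \|a\|_\varphi^2$, and likewise on the right. In particular, $z_0$ is subordinate to $\varphi$. Since $x$ and $y$ commute with $\bM_K$,
$$\langle x\zeta y^*, \zeta\rangle = \sum_\gamma \frac1K \sum_\alpha \big\langle (u_\alpha^* x u_\alpha)\, z_\gamma\, (u_{\alpha-\gamma}^* y u_{\alpha-\gamma})^*, z_\gamma \big\rangle.$$
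By the choice of the $u_\alpha$, this is within $\delta$ of
$$\bE\langle x z_0^u y^*, z_0^u\rangle + \sum_{\gamma \neq 0} \langle \overline x z_\gamma \overline y^*, z_\gamma\rangle.$$
The last sum has modulus at most $\|\overline x\|_\varphi \leq \delta$. With $Z = \bE(z_0^u)$, we get from \eqref{eq-decorrelation} that
\begin{equation}\label{eq-key}
|\langle x\zeta y^*, \zeta\rangle - \langle xZy^*, Z\rangle| \leq 5\delta.
\end{equation}
Lemma \ref{lem-extremal}(2) applies to $Z$ and yields (c). For (b), take $\zeta = a^*\xi_{\widetilde\varphi}$ in the trivial bimodule. Then $W^*a^*W$ is a polynomial in $S$, so $z_0 = Z = \widetilde\varphi(a^*)\xi_{\widetilde\varphi}$, and \eqref{eq-key} is the required inequality.
\end{proof}

We will perturb the state along this partition. The next lemma provides the eigenvalues. They have to separate the blocks $p_ixp_j$ from each other, and also to prevent the elements of $G \setminus \R$ from surviving as symmetries.

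\begin{lem}\label{lem-eigenvalues}
Let $\Lambda \subset \R$ be a countable dense subgroup with dual $G$. Let $\Sigma \subset \Lambda$ be finite, $\varepsilon > 0$, and $\mathcal O \subset G$ an open set containing $[-100/\varepsilon, 100/\varepsilon]$.

There are arbitrarily large $K$, elements $\lambda_1, \dots, \lambda_K \in \Lambda \cap [0,\varepsilon]$ and $0 < \varepsilon' \leq \varepsilon/2$ such that, with $\kappa(g) = |\frac1K\sum_i \langle g, \lambda_i\rangle|^2$, we have:
\begin{itemize}
\item[(i)] $\kappa(g) \leq 1/2$ for all $g \in G \setminus \mathcal O$;
\item[(ii)] $\kappa(t) \leq 1/2$ for all $t \in \R$ with $100/\varepsilon \leq |t| \leq 100/\varepsilon'$;
\item[(iii)] $|(\lambda_i - \lambda_j) - (\lambda_{i'} - \lambda_{j'}) + s| \geq K^5\varepsilon'$ for all $s \in \Sigma$, unless $(i,j) = (i',j')$, or $i = j$ and $i' = j'$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\delta = \varepsilon/100$. Suppose that $|\langle g,\lambda\rangle - 1| \leq 1/2$ for all $\lambda \in \Lambda \cap [-\delta,\delta]$. Applying this to the multiples of $\lambda$, we see that $|\arg\langle g,\lambda\rangle| \leq 1/k$ whenever $|\lambda| \leq \delta/k$. So $g$ is continuous and $g \in [-1/\delta, 1/\delta]$. By compactness, there is then a finite set $E \subset \Lambda \cap [-\delta,\delta]$ such that $\max_{\lambda \in E}|\langle g,\lambda\rangle - 1| > 1/2$ for every $g \notin \mathcal O$.

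Choose a F\o lner set $X \subset \Lambda$ in which at most $|X|/20$ points $a$ satisfy $a + E \not\subset X$. For $s \in \R$, put $X_s = X \cap [s, s+\varepsilon/2]$ and $Y_s = \{a \in X_s : a + E \not\subset X_s\}$. Then
$$\int_\R |Y_s| \rd s \leq \Big(\frac{\varepsilon}{40} + 2\delta\Big)|X| < \frac18 \cdot \frac{\varepsilon}{2}|X| = \frac18\int_\R |X_s| \rd s,$$
so $|Y_s| < |X_s|/8$ for some $s$. Let $m_1$ be the uniform measure on $X_s - \min X_s \subset \Lambda \cap [0,\varepsilon/2]$. Translation by any $\lambda \in E$ moves $m_1$ by at most $1/4$ in $\ell^1$-norm. Hence $|\widehat m_1(g)| \leq 1/2$ for $g \notin \mathcal O$.

Let $\eta \in \Lambda$ be positive and small. Put $L = \lfloor \varepsilon/(2\eta) \rfloor$, $K = \lfloor L^{1/10} \rfloor$ and $\varepsilon' = 100\eta/\pi$. Let $m_2$ be the uniform measure on $\{0, \eta, \dots, (L-1)\eta\}$. For $100/\varepsilon \leq |t| \leq 100/\varepsilon' = \pi/\eta$, we have $|\widehat m_2(t)| \leq \pi/(L\eta|t|) \leq 1/2$.

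Take $\lambda_i = a_i + b_i$, where the $a_i$ have law $m_1$, the $b_i$ have law $m_2$, and all are independent. We check that (i), (ii) and (iii) hold with probability tending to $1$ as $\eta \to 0$.

For each of the finitely many $a$ in the support of $m_1$, the function $\frac1K\sum_{i : a_i = a} z^{b_i/\eta}$ is $L$-Lipschitz on the unit circle. By Hoeffding's inequality on a net of $O(L)$ points, it is uniformly within any prescribed distance of its mean, outside an event of probability $O(Le^{-cK})$. So, with probability tending to $1$,
$$\sup_{g \in G} \Big|\frac1K\sum_i \langle g,\lambda_i\rangle - \widehat m_1(g)\widehat m_2(g)\Big| \leq \frac15.$$
This implies (i) and (ii). In each expression in (iii), some $b_k$ occurs with a nonzero integer coefficient. Conditioning on the other variables, the inequality fails with probability $O(K^5/L)$. There are at most $K^4|\Sigma|$ expressions, and $K^9/L \to 0$.
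\end{proof}

\begin{thm}\label{thm-MSJ}
Let $M$ be any McDuff factor of type ${\rm III_1}$ with separable predual that has an extremal almost periodic state.

Then $M$ has a normal faithful state $\varphi$ with minimal self-joinings: every Markov map of $(M,\varphi)$ has the form \eqref{eq-MSJ}. Such states are norm dense among the normal states of $M$.
\end{thm}

\begin{proof}
Once one such state exists, density follows from the Connes--St\o rmer theorem \cite{CS76}, by which every unitary orbit of normal states on a type ${\rm III_1}$ factor is norm dense. Below, the constants implied by $O(\cdot)$ are absolute.

{\bf Construction of the state.} Let $\varphi_0$ be an extremal state on $M_0 = M$, with point spectrum $\Lambda$, and fix a compatible metric $d$ on $G$. Fix eigenoperators $x_0, x_1, \dots \in \Ball(M_0)$ with $\sigma$-weakly dense span, and put $\varepsilon_0 = 1/4$. We define by induction algebras $M_{n+1} = M_n \otimes \bM_{K_n}$, extremal states $\varphi_n$ on $M_n$ with point spectrum $\Lambda$, numbers $\varepsilon_{n+1} \leq \varepsilon_n/2$ and continuous functions $\kappa_n : G \to [0,1]$.

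Suppose that $M_n$, $\varphi_n$, $\varepsilon_n$ and $\kappa_0, \dots, \kappa_{n-1}$ are given. Let $F_n$ consist of the elements $x_i \otimes e$, where $i \leq n$ and $e$ is $1$ or a matrix unit of $\bM_{K_0} \otimes \dots \otimes \bM_{K_j}$ for some $j < n$. By Lemma \ref{lem-extremal}(1), they have finite spectrum for $\varphi_n$. Let $\Sigma_n \subset \Lambda$ be a finite set containing $0$ and the eigenvalues that occur. Let $\mathcal O_n$ be the open set of all $g \in G$ for which there is $t \in \R$ with
$$|t| \leq 100/\varepsilon_n, \qquad d(g,t) < 2^{-n}, \qquad |\kappa_k(g) - \kappa_k(t)| < 1/4 \quad \text{for all } k < n.$$
Apply Lemma \ref{lem-eigenvalues} to $\Sigma_n - \Sigma_n$, $\varepsilon_n$ and $\mathcal O_n$, and call the outcome $K_n$, $(\lambda_i)$, $\varepsilon_{n+1}$, $\kappa_n$. We take $K_n \geq 2^n|\Sigma_n|^2$ and so large that Lemma \ref{lem-key} gives a partition $(p_i)$ in $M_{n+1}$, with tolerance $2^{-n}$, for the set $F_n \cup \{(x - \varphi_n(x))/2 : x \in F_n\}$. Put $h_n = \sum_i \lambda_i p_i$, and let $\varphi_{n+1}$ be the state proportional to $(\varphi_n \otimes \tr)(e^{h_n} \,\cdot\,)$. It is extremal with point spectrum $\Lambda$, by Lemma \ref{lem-extremal}(1).

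As $M$ is McDuff, we may identify it with $M_0 \ovt \overline{\bigotimes}_n (\bM_{K_n}, \tr)$. We extend each $\varphi_n$ to $M$ by the trace and write $\sigma^n = \sigma^{\varphi_n}$. Since $0 \leq h_n \leq \varepsilon_n$ and $h_n \in M_{\varphi_n}$, we have
$$e^{-\varepsilon_n}\varphi_n \leq \varphi_{n+1} \leq e^{\varepsilon_n}\varphi_n, \qquad \|\xi_{\varphi_{n+1}} - \xi_{\varphi_n}\| \leq \varepsilon_n, \qquad \|\sigma_t^{n+1} - \sigma_t^n\| \leq 2\varepsilon_n|t|.$$
So $\varphi_n$ converges in norm to a normal faithful state $\varphi$, and
\begin{equation}\label{eq-limit}
\varphi \leq e^{2\varepsilon_n}\varphi_n, \qquad \|\sigma_t^\varphi - \sigma_t^n\| \leq 4\varepsilon_n|t| \quad (t \in \R).
\end{equation}

{\bf Correlations.} For $x, y \in M$ and $g \in G$, put
$$c_n^{x,y}(g) = (\sigma_g^n(x) - \varphi_n(x) \mid y)_{\varphi_n}.$$
We have $\sigma_g^{n+1} = \sigma_g^n \circ \Ad(a)$, where $a = \sum_i \langle g,\lambda_i\rangle p_i$ and $|\varphi_n(a)|^2 = \kappa_n(g)$. For $x, y \in F_n$, apply Lemma \ref{lem-key}(b) to $(x - \varphi_n(x))/2$ and $\sigma^n_{-g}(y)$. Since $\varepsilon_n \leq 2^{-n}$, we get $c_{n+1}^{x,y} = \kappa_n c_n^{x,y} + O(2^{-n})$ uniformly on $G$. As $0 \leq \kappa_n \leq 1$, it follows that
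\begin{equation}\label{eq-product}
\forall n > q,\ \forall x, y \in F_q, \quad c_n^{x,y} = \kappa_q \cdots \kappa_{n-1}\, c_q^{x,y} + O(2^{-q}).
\end{equation}
We also note that
\begin{equation}\label{eq-real}
\text{if } g \in G \text{ and } \kappa_n(g) \to 1, \text{ then } g \in \R.
\end{equation}
Indeed, suppose that $\kappa_n(g) > 3/4$ for all $n \geq q$. By Lemma \ref{lem-eigenvalues}(i), $g \in \mathcal O_n$ for these $n$. So there is $t_n \in \R$ with $|t_n| \leq 100/\varepsilon_n$, $d(g,t_n) < 2^{-n}$ and $\kappa_k(t_n) > 1/2$ for $q \leq k < n$. Using Lemma \ref{lem-eigenvalues}(ii) for $k = n-1, \dots, q$ in turn, we find $|t_n| \leq 100/\varepsilon_q$. Hence $g$ lies in the compact set $[-100/\varepsilon_q, 100/\varepsilon_q]$.

{\bf Approximation of a Markov map.} Let $\Phi$ be a Markov map of $(M,\varphi)$. Let $\zeta = 1 \otimes \xi_\varphi$ in the bimodule $M \otimes_\Phi \rL^2(M)$. It is subordinate to $\varphi$, and the form
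$$\omega(x,y) := \langle x\zeta y^*, \zeta\rangle = (\Phi(x) \mid y)_\varphi$$
satisfies $\omega(\sigma_t^\varphi(x), \sigma_t^\varphi(y)) = \omega(x,y)$. Let $a \in M(\varphi_{n+1},\alpha)$ and $b \in M(\varphi_{n+1},\beta)$ be contractions. By \eqref{eq-limit}, $|e^{\ri t(\alpha-\beta)} - 1|\,|\omega(a,b)| \leq 8\varepsilon_{n+1}|t|$. Letting $t \to 0$ gives
\begin{equation}\label{eq-frequency}
|\alpha - \beta|\,|\omega(a,b)| \leq 8\varepsilon_{n+1}.
\end{equation}

Fix $n$, and let $(p_i)$ and $(\lambda_i)$ be those of step $n$. Let $x, y \in F_n$ and $x^\circ = x - \varphi_n(x)$. Decompose $x^\circ$ and $y$ into eigenoperators $x_s$ and $y_{s'}$ of $\varphi_n$, with $s, s' \in \Sigma_n$; these have norm at most $2$. Then $p_i x_s p_j \in M(\varphi_{n+1}, s + \lambda_i - \lambda_j)$, and
$$\omega(x^\circ, y) = \sum \omega(p_i x_s p_j,\, p_{i'} y_{s'} p_{j'}).$$
By \eqref{eq-frequency}, the terms covered by Lemma \ref{lem-eigenvalues}(iii) contribute $O(K_n^4|\Sigma_n|^2K_n^{-5}) = O(2^{-n})$ in total. Put $\zeta_n = \sum_i p_i\zeta p_i$, $x_D = \sum_i p_i x^\circ p_i$ and $y_D = \sum_i p_i y p_i$. The remaining terms add up to
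$$\langle x^\circ\zeta_n y^*, \zeta_n\rangle + \omega(x_D, y_D) - \langle x_D\zeta_n y^*, \zeta_n\rangle.$$
By \eqref{eq-limit}, $e^{-\varepsilon_n}\zeta$ is subordinate to $\varphi_n$. So is $e^{-\varepsilon_n}\zeta_n$, which is an average of its conjugates by unitaries of $\sum_i \C p_i$. Hence the last two terms are $O(2^{-n})$, by Lemma \ref{lem-key}(a). Lemma \ref{lem-key}(c) now gives a positive measure $\nu_n$ on $G$, of mass at most $e^{2\varepsilon_n}$, such that
\begin{equation}\label{eq-closure}
\forall x, y \in F_n, \quad (\Phi(x) - \varphi_n(x) \mid y)_\varphi = \int_G c_n^{x,y} \rd\nu_n + O(2^{-n}).
\end{equation}

{\bf Passing to the limit.} Along a subsequence of the $n$'s, the measures $\kappa_q \cdots \kappa_{n-1}\nu_n$ converge weak$^*$ to some $\rho_q$, for every $q$. We have $\rho_q(G) \leq 1$ and $\rho_q = \kappa_q\rho_{q+1}$. So $\rho_q$ increases to a measure $\rho$ of mass at most $1$, and $\rho_q = (\prod_{n \geq q}\kappa_n)\rho$. By \eqref{eq-real}, each $\rho_q$ is carried by $\R$, and hence so is $\rho$. By \eqref{eq-product} and \eqref{eq-closure},
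$$\forall x, y \in F_q, \quad (\Phi(x) - \varphi(x) \mid y)_\varphi = \int_\R c_q^{x,y}(t) \rd\rho_q(t) + O(2^{-q}).$$
For real $t$, \eqref{eq-limit} gives $c_q^{x,y}(t) \to (\sigma_t^\varphi(x) - \varphi(x) \mid y)_\varphi$ as $q \to \infty$. By dominated convergence,
$$(\Phi(x) - \varphi(x) \mid y)_\varphi = \int_\R (\sigma_t^\varphi(x) - \varphi(x) \mid y)_\varphi \rd\rho(t)$$
for all $x, y \in \bigcup_q F_q$. This set has $\sigma$-weakly dense span in $M$, so \eqref{eq-MSJ} holds.
\end{proof}

\begin{cor}\label{cor-prime}
Let $\varphi$ be any state with {\rm MSJ} on a type ${\rm III_1}$ factor $M$.
\begin{enumerate}
\item The state $\varphi$ is prime. Thus $\{\sigma_t^\varphi(x) : t \in \R\}$ generates $M$ for every $x \in M \setminus \C1$.
\item Every automorphism of $M$ preserving $\varphi$ equals $\sigma_t^\varphi$ for some $t \in \R$.
\item For every state $\psi \neq \varphi$, the cocycle $([D\psi : D\varphi]_t)_{t \in \R}$ generates $M$. In other words, no proper subalgebra is sufficient for $\{\varphi,\psi\}$ in the sense of \cite{Pe86}.
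\end{enumerate}
\end{cor}

\begin{proof}
The map \eqref{eq-MSJ} acts on $\rL^2(M) \ominus \C\xi_\varphi$ as $\widehat\rho(\log\Delta_\varphi)$. The function $\widehat\rho$ is continuous, and $\log\Delta_\varphi$ has spectrum $\R$ on this space. If $\Phi$ is a conditional expectation, then $\widehat\rho$ takes values in $\{0,1\}$, so it is constant. This gives (1). If $\Phi$ is an automorphism, then $|\widehat\rho| = 1$, so $\rho$ is a Dirac mass. This gives (2). The cocycle in (3) generates a subsystem, which is nontrivial because $\psi \neq \varphi$.
\end{proof}

\begin{cor}\label{cor-examples}
Each of the following factors has a state with {\rm MSJ}:
\begin{enumerate}
\item $Q \ovt R_\infty$, for any factor $Q$ with an almost periodic state, in particular for any factor $Q$ that is not of type ${\rm III_1}$;
\item $Q \ovt R$, where $R$ is the hyperfinite type ${\rm II_1}$ factor, for any full type ${\rm III_1}$ factor $Q$ with an almost periodic state.
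\end{enumerate}
Moreover, every factor embeds with normal faithful expectation into a type ${\rm III_1}$ factor that has a state with {\rm MSJ}.
\end{cor}

\begin{proof}
(1) Factors that are not of type ${\rm III_1}$ have almost periodic states (see \cite{Co74}). Let $\psi$ be an almost periodic state on $Q$, and $\Lambda \subset \R$ a countable dense subgroup containing its point spectrum. Realize $(R_\infty,\chi)$ as the tensor product of the Powers factors of parameters $e^{-\lambda}$, $0 < \lambda \in \Lambda$, with their Powers states. Then $\chi$ is extremal with point spectrum $\Lambda$. An element commuting with the centralizer of $\psi \otimes \chi$ therefore lies in $Q \otimes 1$. It also commutes with $Q(\psi,\lambda) \otimes R_\infty(\chi,-\lambda)$ for every $\lambda \in \Lambda$, so it is scalar. Thus $\psi \otimes \chi$ is extremal and Theorem \ref{thm-MSJ} applies.

(2) By \cite[Section 4]{Co74}, $Q$ has an extremal state, and hence so does $Q \ovt R$.

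Finally, a type ${\rm III_1}$ factor $Q$ lies with expectation in $Q \rtimes_{\sigma_1^\psi} \Z$ for any state $\psi$. This is a factor that is not of type ${\rm III_1}$, so the last assertion follows from (1).
\end{proof}

\section{Amenable subsystems of generic states}\label{section:generic}

We now drop both hypotheses of Theorem \ref{thm-MSJ}. A twist like that of Lemma \ref{lem-key} still rules out amenable subsystems. Indeed, an element close to such a subsystem can be approximated inside a matrix algebra, which supplies the recurrence and the commutation that those hypotheses supplied. In this section $\overline M$ is the conjugate algebra of $M$, and $\overline x \in \overline M$ is the element corresponding to $x$.

\begin{lem}\label{lem-gap}
Let $M$ be any nonamenable type ${\rm III_1}$ factor and $r > 0$. There is $K$ such that, for any factor $P \cong M$ and any state $\psi$ on $P$, there are unitaries $g_{\alpha,k} \in P$, for $\alpha \in \Z/K\Z$ and $k \geq 1$, with
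$$\lim_k \|g_{\alpha,k}\psi - \psi g_{\alpha,k}\| = 0 \quad \text{and} \quad \Big\|\sum_\alpha g_{\alpha,k} \otimes \overline{g_{\alpha,k}}\Big\|_{\min} \leq r^2K.$$
\end{lem}

\begin{proof}
Write $M \cong N \rtimes_\theta \R$, where the continuous core $N$ is a nonamenable type ${\rm II_\infty}$ factor. Take a projection $e \in N$ of trace $1$. By \cite{Co75}, there are $K$ and unitaries $g_\alpha \in eNe$ with $\|\sum_\alpha g_\alpha \otimes \overline{g_\alpha}\|_{\min} < K$. Replacing them by their products of a fixed large length, we may assume that this norm is at most $r^2K$.

On the standard space $\rL^2(\R, \rL^2(N))$ of $M$, the algebra $N$ acts by $(a\xi b)(s) = \theta_{-s}(a)\xi(s)b$. So the unit vectors $\xi_k = k^{1/2}\mathbf 1_{[0,1/k]} \otimes e$ satisfy $\|a\xi_k - \xi_k a\| \to 0$ for all $a \in eNe$, and $\|e\xi_k e\| \to 1$. The normalized vectors $e\xi_ke$ define normal, possibly nonfaithful, states $\psi_k$ on $eMe$ with $\|g_\alpha\psi_k - \psi_k g_\alpha\| \to 0$. By \cite{CS76}, there are isomorphisms $\pi_k : eMe \to P$ with $\|\psi \circ \pi_k - \psi_k\| \to 0$. Put $g_{\alpha,k} = \pi_k(g_\alpha)$.
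\end{proof}

\begin{thm}\label{thm-generic}
Let $M$ be any nonamenable type ${\rm III_1}$ factor with separable predual.

Then the normal faithful states whose only amenable subsystem is $\C1$ form a comeager set of normal states on $M$.
\end{thm}

\begin{proof}
By \cite{MV23}, the faithful ergodic states form a dense $G_\delta$ set, and any nontrivial algebra with an ergodic state is a type ${\rm III_1}$ factor. Put $\delta = 1/100$. For a nonscalar $x \in M$, let $\mathcal F_x$ be the set of ergodic states $\varphi$ that have an amenable subsystem $Q$ with
\begin{equation}\label{eq-near}
|x - \rE_Q(x)|_\varphi \leq \delta\,|x - \varphi(x)|_\varphi.
\end{equation}
Fix a countable strongly dense subset of $\Ball(M)$. An ergodic state with a nontrivial amenable subsystem lies in $\mathcal F_x$ for some nonscalar $x$ in this subset. So it suffices to show that $\mathcal F_x$ is nowhere dense. We fix $\varphi \in \mathcal F_x$ and $Q$ as in \eqref{eq-near}, and find in any open neighborhood $\mathcal V_0$ of $\varphi$ a nonempty open set that misses $\mathcal F_x$.

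{\bf Reduction to a matrix algebra.} We have $Q \neq \C1$, so $Q \cong R_\infty$ by \cite{Ha85}. By \cite{CS76}, there is an extremal state $\chi$ on $Q$, which is an infinite product of states on matrix algebras, such that $\varphi_1 = \chi \circ \rE_Q$ is as close to $\varphi$ as we wish. So, writing $x^\circ = x - \varphi_1(x)$, we may assume that $\varphi_1 \in \mathcal V_0$ and that
$$|x^\circ - b|_{\varphi_1} < 2\delta|x^\circ|_{\varphi_1}$$
for some $b$ with $\varphi_1(b) = 0$ in a finite subproduct $B \subset Q$. Put $\beta = |b|_{\varphi_1} > 0$.

Apply Lemma \ref{lem-paving} to $b$ in $(Q,\chi)$, and let $f$ be the sum of a uniformly random subset of the $f_k$. The mean of $|fbf + f^\perp bf^\perp|^2_{\varphi_1}$ is $\frac12\beta^2 + \frac12|\sum_k f_kbf_k|^2_{\varphi_1}$. So, after enlarging $B$, there is a projection $f \in B \cap M_{\varphi_1}$ such that $b_0 = fbf + f^\perp bf^\perp$ satisfies $|b_0|_{\varphi_1} < 3\beta/4$. The states $\phi \in \mathcal V_0$ with
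\begin{equation}\label{eq-neighborhood}
|b_0|_\phi < \tfrac34\beta, \qquad |b|_\phi > (1-\delta)\beta, \qquad \delta|x - \phi(x)|_\phi + |x^\circ - b|_\phi < 4\delta\beta
\end{equation}
form an open neighborhood $\mathcal V$ of $\varphi_1$.

{\bf The perturbation.} Choose $r$ with $2r\|b\|_\infty \leq \delta\beta$, and take $K$ as in Lemma \ref{lem-gap}. Since $B$ is invariant under $\sigma^{\varphi_1}$, the state $\varphi_1$ is a product state on $M = B \otimes (B' \cap M)$. Let $\varphi_B$ be its restriction to $B$. By \cite{CS76}, we can write $B' \cap M = \bM_K \otimes P$, with $P \cong M$, in such a way that $\varphi_2 = \varphi_B \otimes \tr \otimes\, \psi$ lies in $\mathcal V$ for some state $\psi$ on $P$. Take $g_{\alpha,k} \in P$ as in Lemma \ref{lem-gap}.

Write the shift $S \in \bM_K$ as $e^{\ri h}$ with $h$ selfadjoint. Let $\chi_T$ be the state on $\bM_K$ with density proportional to $e^{h/T}$, so that $\sigma_T^{\chi_T} = \Ad(S)$. Put
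$$\theta = \varphi_B \otimes \chi_T \otimes \psi, \qquad W_k = f\sum_\alpha E_{\alpha\alpha}g_{\alpha,k} + f^\perp, \qquad \theta_k = \theta \circ \Ad(W_k).$$
Since $\|W_k\varphi_2 - \varphi_2W_k\| \to 0$, we have $\limsup_k\|\theta_k - \varphi_2\| \leq \|\chi_T - \tr\|$. As $B$ is finite dimensional, its modular flow is recurrent. So we can fix a large $T$ such that $\theta_k \in \mathcal V$ for large $k$, and $\|\sigma_{jT}^{\varphi_B}(b) - b\|_\infty \leq \delta\beta$ for $0 \leq j < K$.

We have $\sigma_{jT}^{\theta_k}(b) = \Ad(W_k^*\sigma_{jT}^\theta(W_k))(\sigma_{jT}^{\varphi_B}(b))$, where
$$W_k^*\sigma_{jT}^\theta(W_k) = f\sum_\alpha E_{\alpha\alpha}\, g_{\alpha,k}^*\,\sigma_{jT}^\psi(g_{\alpha-j,k}) + f^\perp.$$
The sequences $(g_{\alpha,k})_k$ asymptotically commute with $\psi$. Hence $\sigma_t^\psi(g_{\alpha,k}) - g_{\alpha,k} \to 0$ $\ast$-strongly for every $t$, and multiplying by $g_{\alpha,k}$ or $g_{\alpha,k}^*$ preserves bounded $\ast$-strongly null sequences (see \cite[Section 4]{AH12}). Put
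$$G_j = \sum_\alpha E_{\alpha\alpha}\, g_{\alpha,k}^*\, g_{\alpha-j,k}, \qquad y_j = b_0 + G_j fbf^\perp + G_j^* f^\perp bf.$$
Since $\|a\|_{\theta_k} = \|aW_k^*\|_\theta$, we can fix $k$ so large that $\phi = \theta_k$ lies in $\mathcal V$ and satisfies
\begin{equation}\label{eq-orbit}
\forall\, 0 \leq j < K, \quad |\sigma_{jT}^\phi(b) - y_j|_\phi < 2\delta\beta.
\end{equation}
Thus the states $\phi \in \mathcal V$ that satisfy \eqref{eq-orbit} form a nonempty open set $\mathcal W$. By Haagerup's Cauchy--Schwarz inequality $\|\sum_j a_j \otimes \overline{b_j}\|^2 \leq \|\sum_j a_j \otimes \overline{a_j}\|\,\|\sum_j b_j \otimes \overline{b_j}\|$ (see \cite{Ha83}),
\begin{equation}\label{eq-gap}
\Big\|\sum_j G_j \otimes \overline{G_j}\Big\|_{\min} = \max_{\alpha,\alpha'}\Big\|\sum_j g_{\alpha-j,k} \otimes \overline{g_{\alpha'-j,k}}\Big\|_{\min} \leq r^2K.
\end{equation}

{\bf The set $\mathcal W$ misses $\mathcal F_x$.} Let $\phi \in \mathcal W$, and let $\rE$ be the $\phi$-preserving expectation onto an amenable subsystem. That subsystem is semidiscrete by \cite{Co75}. So $a \otimes \overline{a'} \mapsto (\rE(a) \mid \rE(a'))_\phi$ extends to a positive functional of norm one on $M \otimes_{\min} \overline M$. By \eqref{eq-gap}, the averages over $j$ of $|\rE(G_j fbf^\perp)|_\phi$ and of $|\rE(G_j^* f^\perp bf)|_\phi$ are then at most $r\|b\|_\infty$. Since $\rE$ commutes with $\sigma^\phi$, \eqref{eq-neighborhood} and \eqref{eq-orbit} give
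$$|\rE(b)|_\phi = \frac1K\sum_j|\rE(\sigma_{jT}^\phi(b))|_\phi \leq |b_0|_\phi + 2r\|b\|_\infty + 2\delta\beta \leq (\tfrac34 + 3\delta)\beta.$$
If \eqref{eq-near} held for $\phi$ and $\rE$, then \eqref{eq-neighborhood} would give
$$|b - \rE(b)|_\phi \leq |x - \rE(x)|_\phi + |x^\circ - b|_\phi < 4\delta\beta,$$
and so $|\rE(b)|_\phi > (1 - 5\delta)\beta$. This is impossible for $\delta = 1/100$. Hence $\phi \notin \mathcal F_x$.
\end{proof}

\begin{cor}\label{cor-all}
Every type ${\rm III_1}$ factor $M$ with separable predual has a norm dense set of normal faithful states for which every subsystem other than $\C1$ and $M$ is nonamenable.
\end{cor}

\begin{proof}
If $M$ is nonamenable, use Theorem \ref{thm-generic}. Otherwise $M \cong R_\infty$, and Theorem \ref{thm-MSJ} and Corollary \ref{cor-prime} apply.
\end{proof}

\section{Open problems}

The two hypotheses of Theorem \ref{thm-MSJ} play different roles. Almost periodicity gives a large centralizer and a dense set of elements of finite spectrum. The latter lets a small perturbation of the state give different frequencies to the blocks $p_ixp_j$. For a state with absolutely continuous modular spectrum, small shifts do not separate the spectra of these blocks, and our argument breaks down.

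\begin{prob}
Does every McDuff factor of type ${\rm III_1}$ have a state with MSJ, or at least a prime state?
\end{prob}

The McDuff property gives a matrix algebra that commutes with a given finite set and whose size can be chosen after the law $\mathbf m$ in Lemma \ref{lem-key}. We have no substitute for this in a full factor, where Theorem \ref{thm-generic} excludes only the amenable subsystems.

\begin{prob}
Is there a full type ${\rm III_1}$ factor with a prime state? Does every state on a free Araki--Woods factor of type ${\rm III_1}$ have a proper nontrivial subsystem?
\end{prob}

\end{document}
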